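\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}
\setlist{nosep}
\setlist[enumerate]{label=(\roman*)}

\newcommand{\sO}{\mathscr O}
\newcommand{\sB}{\mathscr B}
\newcommand{\sE}{\mathscr E}
\newcommand{\sF}{\mathscr F}
\newcommand{\sG}{\mathscr G}
\newcommand{\sH}{\mathscr H}
\newcommand{\sI}{\mathscr I}
\newcommand{\sK}{\mathscr K}
\newcommand{\sT}{\mathscr T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\sEnd}{\mathcal{E}nd}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ca}{ca}
\DeclareMathOperator{\coker}{coker}

\numberwithin{equation}{section}
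\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}

\title{The Jacobian ideal kills higher direct images}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Jacobian ideal of a singular variety annihilates $R^if_*\sO_Y$ and $R^if_*\omega_Y$ for all $i>0$ and every resolution $f$, in all characteristics including mixed characteristic. In particular Grauert--Riemenschneider vanishing, which is false in characteristic $p$, always holds up to the Jacobian ideal. Resolutions are not needed: the statement for $\sO$ holds in the limit over all birational models. For an arbitrary quasi-excellent domain of finite dimension, we show that the higher cohomology of this limit is killed by a fixed power of the ideal of the singular locus. We give applications to pairs and to integral models.
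\end{abstract}

\section{Introduction}

Grothendieck asked in 1958 whether the cohomology of the structure sheaf is unchanged by birational morphisms of non-singular varieties \cite[Problem B]{Gro58}. Hironaka settled this in characteristic $0$ \cite{Hir64}. The general answer came half a century later.

\begin{theorem}[Chatzistamatiou--R\"ulling \cite{CR11,CR15}]\label{thm:cr}
If $f\colon Y\to X$ is a projective birational morphism of excellent regular schemes, then $R^if_*\sO_Y=R^if_*\omega_Y=0$ for $i>0$.
\end{theorem}

Theorem~\ref{thm:cr} is the starting point of the theory of rational singularities outside characteristic $0$. Kov\'acs set out to extend it to singular schemes without assuming resolution of singularities \cite{Kov17}. Godfrey treated simple normal crossing pairs, using that work and a conjecture on normal Macaulayfications \cite{God22}.

Two obstacles stand in the way of a version for singular $X$. First, the Grauert--Riemenschneider theorem $R^if_*\omega_Y=0$ \cite{GR70} fails in characteristic $p$, even for terminal threefolds \cite{Tot24,BBK23}. The known substitutes restrict the singularities, and also the degree or the dimension \cite{BKR25,Kaw26}. Second, a resolution may not be available. Resolution over perfect fields has recently been announced (see \cite{PS26} and Remark~2 there), but to our knowledge it remains open in mixed characteristic. Normal Macaulayfications have been constructed by MacBrough \cite{Mac26}. However, they cannot replace resolutions here, since a normal Cohen--Macaulay model of a \emph{regular} scheme can have $R^2f_*\sO\neq0$ \cite{IY24}.

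In degree $0$ there is a classical theorem that is subject to neither obstacle.

\begin{theorem}[Lipman--Sathaye \cite{LS81}]\label{thm:ls}
Let $A\subseteq R$ be a finite, generically separable extension of domains with $A$ regular. Then the Jacobian ideal $\Fitt_0(\Omega_{R/A})$ multiplies the normalization of $R$ into $R$.
\end{theorem}

In this article we prove a theorem on arbitrary singularities that contains both Theorem~\ref{thm:cr} and Theorem~\ref{thm:ls}. All rings and schemes are noetherian.

\begin{definition}\label{def:mod}
A \emph{modification} of an integral scheme $X$ is a proper birational morphism $f\colon Y\to X$ with $Y$ integral. It is a \emph{resolution} if $Y$ is regular. We set
\[
\sH^i_X:=\varinjlim_{f\colon Y\to X}R^if_*\sO_Y,
\]
where the colimit runs over all modifications.
\end{definition}

The $\sH^i_X$ are the higher direct images of the structure sheaf of the Riemann--Zariski space of $X$. They are quasi-coherent, and they commute with restriction to open subsets, since blowups are cofinal among modifications and their centers extend. The sheaf $\sH^0_X$ is the normalization of $\sO_X$.

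Let $S$ be a regular integral scheme. By a \emph{variety of relative dimension $d$ over $S$} we mean an integral scheme $X$ of finite type over $S$ whose generic fiber has dimension $d$ and all of whose fibers have dimension at most $d$. Its \emph{Jacobian ideal} is $J_{X/S}:=\Fitt_d(\Omega_{X/S})$. The main cases are $S=\Spec k$ and $S=\Spec\mathbb Z$. If $Y$ is regular and of finite type over $S$, then $\omega_Y$ denotes its canonical line bundle relative to $S$.

\begin{theorem}\label{thm:jac}
Let $X$ be a variety over a regular integral scheme $S$.
\begin{enumerate}
\item For every resolution $f\colon Y\to X$ and every $i>0$,
\[
J_{X/S}\cdot R^if_*\sO_Y=0\qquad\text{and}\qquad J_{X/S}\cdot R^if_*\omega_Y=0 .
\]
\item Whether or not $X$ has a resolution, $J_{X/S}$ annihilates $\sH^0_X/\sO_X$ and $\sH^i_X$ for all $i>0$.
\end{enumerate}
\end{theorem}

We do not assume that $X$ is normal, Cohen--Macaulay or excellent. In (ii), every individual class is of course torsion, but it is not clear in advance that a single nonzero function kills them all: the torsion on individual models is unbounded even when $X=\mathbb A^2$ (Example~\ref{ex:unbounded}).

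Theorem~\ref{thm:jac} comes from an identity in the derived category, which extends the dual basis formula for the different to higher cohomology. For a ring map $A\to R$ let $\mu\colon R\otimes_AR\to R$ be multiplication. The \emph{Noether different} of $R$ over $A$ is the image under $\mu$ of the annihilator of $\ker\mu$.

\begin{theorem}\label{thm:diff}
Let $A\subseteq R$ be a finite extension of domains with $A$ regular. Let $\psi=\sum_{j=1}^mu_j\otimes v_j\in R\otimes_AR$ annihilate $\ker\mu$, and put $c=\mu(\psi)$. Let $Y\to\Spec R$ be a projective modification, and let $t\colon R\Gamma(Y,\sO_Y)\to A$ be the trace map of the perfect $A$-algebra $R\Gamma(Y,\sO_Y)$. Then there is a projective modification $\pi\colon Y'\to Y$ such that, in $D(A)$,
\[
c\,\pi^*=\sum_{j=1}^m\Bigl(R\Gamma(Y,\sO_Y)\xrightarrow{v_j}R\Gamma(Y,\sO_Y)\xrightarrow{\;t\;}A\xrightarrow{u_j}R\Gamma(Y',\sO_{Y'})\Bigr).
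\]
In particular $c\,\pi^*$ factors through $A^m$. If $V\subseteq\Spec A$ is a dense open set over which $R$ is flat and $Y\to\Spec R$ is an isomorphism, then $\pi$ can be chosen to be an isomorphism over $V$.
\end{theorem}

A general excellent ring has no Jacobian ideal. Its role is then played by the \emph{cohomology annihilator} $\ca(R)$ of Iyengar and Takahashi \cite{IT16}. This is the ideal of those $c\in R$ for which there is an $n$ such that $c\cdot\Ext^j_R(M,N)=0$ for all $j>n$ and all finitely generated $M,N$.

\begin{theorem}\label{thm:uniform}
Let $R$ be a domain of finite dimension $d\geq1$, and let $X=\Spec R$.
\begin{enumerate}
\item Let $c\in\ca(R)$, and let $Y\to X$ be a projective modification which is an isomorphism over a dense open set $V$. Then there is a projective modification $\pi\colon Y'\to Y$, an isomorphism over $V$, such that $c^d\pi^*\colon R\Gamma(Y,\sO_Y)\to R\Gamma(Y',\sO_{Y'})$ factors through $R$ in $D(R)$. Hence $c^d\sH^i_X=0$ for $i>0$.
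\item If $R$ is quasi-excellent and $\mathfrak s$ is the ideal of its singular locus, there is an $N$ with $\mathfrak s^N\sH^i_X=0$ for all $i>0$.
\end{enumerate}
\end{theorem}

Part (ii) is a prediction of Grothendieck's resolution conjecture for quasi-excellent schemes, which we thus confirm in all dimensions. That conjecture also predicts that the $\sH^i_X$ are coherent. We do not prove this. Nor do we prove vanishing for any class of genuinely singular schemes, such as the strongly $F$-regular ones.

\subsection{Overview}

Suppose $Y$ is a modification of a regular affine scheme $\Spec A$, and let $a\in H^i(Y,\sO_Y)$ with $i>0$. Multiplication by $a$ is an endomorphism of degree $i$ of the perfect complex $C=R\Gamma(Y,\sO_Y)$. Its trace lies in $H^i(\Spec A,\sO)=0$. Now pull $C$ back to $Y$, where it becomes the direct image of the structure sheaf of $Y\times^L_AY$. The trace becomes a sum of contributions from the diagonal and from sheaves lying over a proper closed subset of $Y$. The diagonal contributes $a$. Our main technical result, Proposition~\ref{prop:torsion}, says that each of the other contributions dies on a blowup of $Y$. Therefore so does $a$.

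Comparing a self-product with its diagonal is the strategy of \cite{CR11,CR15}. Indeed, when $Y$ and $A$ are smooth over a perfect field, the formula of Theorem~\ref{thm:diff} on cohomology can also be approached through the action of cycles constructed in \cite{CR11}. Traces of sheaves have the advantage that they make sense when $Y$ is singular. Using flattening as a substitute for resolution is an idea we take from Kerz and Strunk \cite{KS17}.

Section~\ref{sec:traces} studies traces, and Section~\ref{sec:product} carries out the comparison with the diagonal. Section~\ref{sec:proofs} treats a singular ring $R$ in two ways. Either we form the self-product over a regular subring and use $\psi$ to remove the other generic components, or we form it over $R$, truncate, and use $\ca(R)$ to control the error. Section~\ref{sec:apps} contains the applications, including a proof of Godfrey's invariance statement that uses no Macaulayfication. Appendix~\ref{sec:examples} gives examples.

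\section{Traces and blowups}\label{sec:traces}

\subsection{Traces of perfect complexes}

We write $D(Y)$ for the stable $\infty$-category of quasi-coherent complexes. Tensor products and pullbacks of complexes are derived, and equalities of morphisms are meant in the homotopy category.

Let $M$ be perfect and $Q$ arbitrary. The \emph{trace} of a morphism $\alpha\colon Q\otimes M\to M$ is the composite $\tr(\alpha)\colon Q\to M\otimes M^\vee\to\sO_Y$. If $Q$ is an algebra and $M$ is a $Q$-module, we write $\tr_M\colon Q\to\sO_Y$ for the trace of the action. We use three standard properties; see \cite[V.3.7]{Ill71} and \cite{GPS14}.
\begin{enumerate}[(T1)]
\item The trace is $\Gamma(Y,\sO_Y)$-linear in $\alpha$, natural in $Q$, and compatible with pullback.
\item If $M,N$ are perfect, $\beta\colon Q\otimes M\to N$ and $\gamma\colon N\to M$, then $\tr(\gamma\circ\beta)=\tr(\beta\circ(1\otimes\gamma))$.
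\item If $M_1\to M_2\to M_3$ is a cofiber sequence of $Q$-modules which are perfect over $\sO_Y$, then $\tr_{M_2}=\tr_{M_1}+\tr_{M_3}$.
\end{enumerate}

The following consequence is well known (compare \cite{Bha12}).

\begin{lemma}\label{lem:split}
If $Y$ is regular and $\pi\colon Y'\to Y$ is a modification, then $\sO_Y\to R\pi_*\sO_{Y'}$ has a left inverse.
\end{lemma}

\begin{proof}
The algebra $R\pi_*\sO_{Y'}$ is perfect because $Y$ is regular. Its trace map sends $1$ to its rank, which is $1$.
\end{proof}

\subsection{The trace of a coherent sheaf}

For the rest of this section, $Y$ is an integral scheme that is projective over a ring, and $U\subseteq Y$ is a dense open set. Let $g\colon\PP^N_Y\to Y$ be the projection and $Z\subseteq\PP^N_Y$ a closed subscheme. A \emph{$U$-blowup} $\pi\colon Y'\to Y$ is a finite composition of blowups with centers disjoint from $U$. Any two are dominated by a third. A prime denotes ordinary base change to $Y'$. The words ``flat'' and ``torsion'' always refer to the base.

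We use the flattening theorem \cite[I, Thm.~5.2.2]{RG71} in the following form: if a coherent sheaf $\sF$ on $\PP^N_Y$ is flat over $U$, then $\sF'/(\text{torsion})$ is flat for a suitable $U$-blowup.

\begin{lemma}\label{lem:image}
Let $\varphi\colon\sG\to\sE$ be a map of coherent sheaves on $\PP^N_Y$, where $\sE$ is flat and the image of $\varphi$ is flat over $U$. Then there is a $U$-blowup over which the image of $\varphi'$ is flat. This remains true after any further $U$-blowup.
\end{lemma}

\begin{proof}
The image of $\varphi'$ is a torsion-free quotient of $(\operatorname{im}\varphi)'$, and the two agree over $U$. So it equals $(\operatorname{im}\varphi)'/(\text{torsion})$.
\end{proof}

\begin{definition}
A coherent $\sO_Z$-module $\sF$ is \emph{good} if it has Tor-dimension at most $1$ over $Y$. In that case $Rg_*\sF$ is perfect, and we put
\[
T_\sF:=\tr_{Rg_*\sF}\colon Rg_*\sO_Z\longrightarrow\sO_Y .
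\]
We use the same notation for any $\sF$ such that $Rg_*\sF$ is perfect. A morphism $Q\to\sO_Y$ in $D(Y)$ is \emph{negligible} if its pullback to some $U$-blowup is zero.
\end{definition}

Negligible morphisms are closed under sums and under precomposition with arbitrary morphisms. The kernel of a surjection of good sheaves is good.

A good sheaf has a presentation
\begin{equation}\label{eq:pres}
0\to\sB\to\sE\to\sF\to0
\end{equation}
on $\PP^N_Y$ with $\sE$ locally free and $\sB$ flat. On a $U$-blowup the map $\sB'\to\sE'$ is still injective, because it is so over $U$ and $\sB'$ is torsion-free. Hence $\sF'$ is good and $\pi^*Rg_*\sF=Rg'_*\sF'$. By (T1), $\pi^*T_\sF$ is the composite of $T_{\sF'}$ with the base change map $\pi^*Rg_*\sO_Z\to Rg'_*\sO_{Z'}$. So in proving that $T_\sF$ is negligible, we may replace $Y$ by a $U$-blowup.

\subsection{Torsion sheaves have negligible trace}

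\begin{proposition}\label{prop:torsion}
If $\sF$ is good and vanishes over $U$, then $T_\sF$ is negligible.
\end{proposition}

\begin{proof}
\emph{Step 1: twisting.} Tensoring $\sF(m)$ with the Koszul complex of the homogeneous coordinates, which is locally split exact, and applying (T3), we get
\[
\sum_{j=0}^{N+1}(-1)^j\binom{N+1}{j}T_{\sF(m+j)}=0\qquad\text{for all }m.
\]
By descending induction, it suffices to show that $T_{\sF(m)}$ is negligible for every large $m$.

\emph{Step 2: the choice of $m$.} Fix a presentation \eqref{eq:pres}. The flat sheaves $\sB$ and $\sE$ agree over $U$, so all their fibers have the same Hilbert polynomial $\chi$. Mumford's theorem \cite[Thm.~5.3]{Nit05} bounds the regularity of a subsheaf of $\sO_{\PP^N}^{\oplus s}$ in terms of $N$, $s$ and its Hilbert polynomial, over any field. Write $\sB\oplus\sE$, on each member of a finite affine cover of $Y$, as a quotient of some $\sO(-l)^{\oplus s}$. We obtain an $m_0$ with the following property.
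\begin{itemize}
\item[$(*)$] For every field-valued point $y$ of $Y$ and every quotient of $(\sB\oplus\sE)_y$ with Hilbert polynomial $\chi$, both the quotient and the kernel are $m_0$-regular.
\end{itemize}
This property persists under any base change. Fix $m\geq m_0$. Applying $(*)$ to $\sB_y$ and $\sE_y$ shows that $B=Rg_*\sB(m)$ and $E=Rg_*\sE(m)$ are vector bundles of the same rank $r$, compatible with base change. The map $B\to E$ is an isomorphism over $U$.

\emph{Step 3: a filtration.} Blow up so that the ideals of $k\times k$ minors of $B\to E$ become invertible for $k=1,\dots,r$. The map is then locally equivalent to a diagonal matrix with entries $d_1\mid d_2\mid\dots\mid d_r$. Indeed, over a local ring some entry divides all the others; we clear its row and column and continue by induction. The product $d_1\cdots d_k$ generates the ideal of $k\times k$ minors. So the $d_k$ define global effective Cartier divisors
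\[
0=D_0\leq D_1\leq\dots\leq D_r,
\]
disjoint from $U$. Let $\sG_k=\sB+\sE(-D_k)$ be the image of $\sB\oplus\sE(-D_k)\to\sE$. By Lemma~\ref{lem:image}, after a further $U$-blowup every $\sG_k$ is flat.

Locally on $Y$, the sheaf $\sG_k$ is now a flat quotient of $\sB\oplus\sE$ with Hilbert polynomial $\chi$. By $(*)$ and cohomology and base change, the $m$-th twists of $\sG_k$ and of the kernel have no higher direct images. Therefore
\[
Rg_*\sG_k(m)=B+E(-D_k)\subseteq E .
\]
The sheaves $\sF_k=\sG_k/\sB=\sO_Y(-D_k)\cdot\sF$ form a decreasing chain of $\sO_Z$-submodules of $\sF=\sF_0$. Since $E(-D_r)\subseteq B$, we have $Rg_*\sF_r(m)=0$.

\emph{Step 4: the graded pieces.} Fix $k<r$. Let $\iota\colon H\to Y$ be the inclusion of the effective Cartier divisor $D_{k+1}-D_k$. The sheaf $\mathscr P=(\sF_k/\sF_{k+1})(m)$ is a module on $Z_H=Z\times_YH$. Let $h\colon Z_H\to H$ be the projection. By Step 3,
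\[
\iota_*Rh_*\mathscr P=\bigl(B+E(-D_k)\bigr)/\bigl(B+E(-D_{k+1})\bigr).
\]
The diagonal form shows that $L=Rh_*\mathscr P$ is a vector bundle of rank $r-k$ on $H$. In particular $\iota_*L$ is perfect on $Y$. The action of $Rg_*\sO_Z$ on it factors as
\[
Rg_*\sO_Z\to\iota_*Rh_*\sO_{Z_H}\to\iota_*\sEnd_H(L)\to R\sEnd_Y(\iota_*L).
\]
So $T_{\mathscr P}$ factors through a morphism $\iota_*\sEnd_H(L)\to\sO_Y$ in $D(Y)$. This is a morphism from a torsion sheaf to a torsion-free sheaf, both placed in degree $0$, so it vanishes.

By (T3), $T_{\sF(m)}=0$ on the blowup we have reached.
\end{proof}

\begin{corollary}\label{cor:psi}
Let $\sF$ be good and flat over $U$, and let $\psi\in\Gamma(Z,\sO_Z)$ annihilate $\sF$ over $U$. Then $T_\sF\circ\psi$ is negligible, where $\psi$ acts on $Rg_*\sO_Z$ by multiplication.
\end{corollary}

\begin{proof}
After a $U$-blowup, $\overline\sF=\sF/(\text{torsion})$ is flat. The torsion subsheaf is then good and vanishes over $U$, so its trace is negligible. As $\overline\sF$ is torsion-free, it is killed by $\psi$. Thus $T_{\overline\sF}$ factors through $Rg_*(\sO_Z/\psi\sO_Z)$, and $T_{\overline\sF}\circ\psi=0$. Now apply (T3).
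\end{proof}

\section{The derived self-product and its diagonal}\label{sec:product}

\subsection{Making the Tor sheaves good}

Let $A\subseteq R$ be a finite extension of domains; for now $A$ need not be regular. Let $Y\to\Spec R$ be a projective modification, and put $C=R\Gamma(Y,\sO_Y)$. Choose a dense open $V\subseteq\Spec A$ over which $R$ is flat and $Y\to\Spec R$ is an isomorphism. Let $U\subseteq Y$ be its preimage.

For a $U$-blowup $\pi\colon Y'\to Y$, consider the derived fiber product and its underlying scheme,
\[
\cZ=Y'\times^L_AY,\qquad Z=Y'\times_AY,
\]
and write $g$ for their projections to $Y'$. The cohomology sheaves of $\sO_\cZ$ are the coherent $\sO_Z$-modules
\[
\sT_j=h^{-j}(\sO_\cZ)=\mathcal Tor^A_j(\sO_{Y'},\sO_Y).
\]
Derived base change gives an identification of algebras
\begin{equation}\label{eq:bc}
Rg_*\sO_\cZ=\sO_{Y'}\otimes_AC .
\end{equation}

\begin{lemma}\label{lem:tor}
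For every $l\geq0$ there is a $U$-blowup $Y'\to Y$ for which $\sT_0,\dots,\sT_l$ are good. For $j>0$ the sheaf $\sT_j$ vanishes over $U$.
\end{lemma}

\begin{proof}
Embed $Y$ in $\PP^N_A$, and resolve $\sO_Y$ by a possibly infinite complex $\sE_\bullet$ of vector bundles. Then $\sT_j$ is the $j$-th homology of the pullback of $\sE_\bullet$ to $\PP^N_{Y'}$. Since $Y$ is flat over $V$, this pullback is, over $U$, a resolution of a flat sheaf. This proves the second assertion, and it shows that the images of the differentials are flat over $U$. By Lemma~\ref{lem:image} we can make the images of the first $l+1$ differentials flat. Their kernels are then flat too. So each $\sT_j$ with $j\leq l$ is the quotient of a flat sheaf by a flat subsheaf.
\end{proof}

\subsection{Comparison with the diagonal}

Fix $l$ and $Y'$ as in Lemma~\ref{lem:tor}, and put
\[
\sK=\tau^{\geq-l}\sO_\cZ,\qquad M=Rg_*\sK .
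\]
Then $M$ is a module over the algebra \eqref{eq:bc}, and it is perfect on $Y'$. The graph of $\pi$ is a section $\gamma\colon Y'\to Z$ of $g$. Restriction along $\gamma$ is a map of algebras
\[
\epsilon\colon\sO_{Y'}\otimes_AC\to\sO_{Y'},
\]
which is adjoint to $\pi^*\colon C\to R\Gamma(Y',\sO_{Y'})$. The pullback of $\epsilon$ to a further blowup has the same description.

\begin{proposition}\label{prop:diag}
Let $\psi=\sum u_j\otimes v_j\in R\otimes_AR$ annihilate $\ker\mu$, and let it act on $\sO_{Y'}\otimes_AC$ by $\sum u_j\otimes v_j$. Then
\[
\tr_M\circ\,\psi-\mu(\psi)\,\epsilon\colon\ \sO_{Y'}\otimes_AC\to\sO_{Y'}
\]
is negligible.
\end{proposition}

\begin{proof}
Let $\sI$ be the kernel of $\sT_0=\sO_Z\to\gamma_*\sO_{Y'}$. It is good. The truncations of $\sK$ and this exact sequence give a finite filtration of $\sK$ in $\sO_\cZ$-modules, whose graded pieces are shifts of $\sO_Z$-modules. Let $q\colon Rg_*\sO_\cZ\to Rg_*\sO_Z$ be the natural map of algebras. By (T3),
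\[
\tr_M=\epsilon+T_\sI\circ q+\sum_{j=1}^l(-1)^j\,T_{\sT_j}\circ q .
\]
We precompose with $\psi$, which commutes with $q$. The first term becomes $\mu(\psi)\epsilon$. The terms with $j\geq1$ are negligible by Proposition~\ref{prop:torsion}. Over $U$, the scheme $Z$ is the part of $\Spec(R\otimes_AR)$ lying over $V$, and $\sI$ is the sheaf attached to $\ker\mu$. So over $U$ the sheaf $\sI$ is flat and killed by $\psi$. Hence $T_\sI\circ\psi$ is negligible by Corollary~\ref{cor:psi}.
\end{proof}

\section{Annihilation of higher direct images}\label{sec:proofs}

\subsection{The different formula}

\begin{proof}[Proof of Theorem~\ref{thm:diff}]
We use the notation of Section~\ref{sec:product}. Since $A$ is regular, $C$ is perfect over $A$ and $\sO_Y$ is perfect on $\PP^N_A$. So there is an $l$, independent of $Y'$, with $\sT_j=0$ for $j>l$. For this $l$ we have $\sK=\sO_\cZ$ and $M=\sO_{Y'}\otimes_AC$, and therefore $\tr_M=1\otimes t$. By Proposition~\ref{prop:diag}, after replacing $Y'$ by a $U$-blowup,
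\[
c\,\epsilon=\sum_ju_j\otimes(t\circ v_j)\colon\ \sO_{Y'}\otimes_AC\to\sO_{Y'} .
\]
The asserted formula is the adjoint of this equality.
\end{proof}

\subsection{The Jacobian ideal}

\begin{lemma}\label{lem:qf}
Let $A$ be a regular domain, $X$ an integral affine scheme, and $X\to\Spec A$ a dominant quasi-finite morphism. Then $\Fitt_0(\Omega_{X/A})$ annihilates $\sH^0_X/\sO_X$ and $\sH^i_X$ for $i>0$. For any resolution $f\colon Y\to X$, it also annihilates $R^if_*\sO_Y$ and $R^if_*\omega_{Y/A}$ for $i>0$.
\end{lemma}

\begin{proof}
By Zariski's main theorem, $X$ is open in $\Spec R$ for a domain $R$ finite over $A$. Put $I=\ker\mu$. As $\Omega_{R/A}=I/I^2$, we have
\[
\Fitt_0(\Omega_{R/A})=\mu(\Fitt_0I)\subseteq\mu(\operatorname{Ann}I).
\]
So Theorem~\ref{thm:diff} applies to every $c\in\Fitt_0(\Omega_{R/A})$, and these elements generate $\Fitt_0(\Omega_{X/A})$.

On $H^0$ the formula reads $cb=\sum u_j\,t(v_jb)$, and the right side lies in $R$. On $H^i$ with $i>0$ it reads $c\,\pi^*=0$. Projective modifications are cofinal, so this proves the first assertion. For a resolution, $R^if_*\sO_Y$ injects into $\sH^i_X$ by Lemma~\ref{lem:split}.

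It remains to treat $\omega$. By Nagata compactification, $Y$ is the restriction to $X$ of a modification $\overline Y\to\Spec R$. Apply Theorem~\ref{thm:diff} to a projective modification dominating $\overline Y$. We get a modification $\pi\colon\overline Y{}'\to\overline Y$ such that $c\,\pi^*$ factors through $A^m$. Let $h\colon\overline Y\to\Spec A$ be the structure map. Applying $R\Hom_A(-,A)$ and Grothendieck duality, we see that $c$ times the duality trace
\[
R\Gamma(\overline Y{}',\pi^!h^!A)\longrightarrow R\Gamma(\overline Y,h^!A)
\]
factors through $A^m$. So for $i>0$ the image of this $R$-linear map on $H^i$ is killed by $c$. Over $X$ we have $h^!A|_Y=\omega_{Y/A}$. There the map $R\pi_*\pi^!\omega_{Y/A}\to\omega_{Y/A}$ is dual to $\sO_Y\to R\pi_*\sO$, so it is split surjective by Lemma~\ref{lem:split}. Hence $c$ kills $R^if_*\omega_{Y/A}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:jac}]
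The statement is local, so let $S=\Spec\Lambda$ and $X=\Spec R$, where $R$ is generated over $\Lambda$ by $x_1,\dots,x_n$. Fix a closed point $x\in X$, with maximal ideal $\fm$ and image $s\in S$. Let $\mathfrak b\subseteq R_\fm$ be the annihilator of the stalk at $x$ of one of the sheaves in the theorem. Computing with minors of the Jacobian matrix gives
\[
J_{X/S}=\sum_{i_1<\dots<i_d}\Fitt_0\bigl(\Omega_{R/\Lambda}/\langle dx_{i_1},\dots,dx_{i_d}\rangle\bigr).
\]
After renumbering, it is enough to show that $F=\Fitt_0(\Omega_{R/\Lambda}/\langle dx_1,\dots,dx_d\rangle)$ maps into $\mathfrak b$.

Fix $N\geq1$. We claim that there are $y_j\equiv x_j\bmod\fm^{N+1}$ such that $(y_1,\dots,y_d)\colon X\to\mathbb A^d_S$ is quasi-finite at $x$. Suppose that the fiber of $(y_1,\dots,y_{j-1})$ through $x$ has dimension at most $d-j+1$ at $x$. Let $\fp_1,\dots,\fp_r$ be the generic points of its positive-dimensional components through $x$. Choose $z\in\fm^{N+1}$ outside all the $\fp_a$. For $e\neq e'$, the element $z^e-z^{e'}$ of $(R/\fp_a)\otimes_\Lambda\kappa(s)$ is nonzero and is not a unit, so it is transcendental over $\kappa(s)$. Hence, for each $a$, at most one of the elements $x_j+z^e$ with $e\geq1$ is algebraic over $\kappa(s)$ modulo $\fp_a$. Choose $y_j=x_j+z^e$ transcendental modulo all the $\fp_a$. The fiber of $(y_1,\dots,y_j)$ then has dimension at most $d-j$ at $x$. This proves the claim.

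The resulting map is quasi-finite on an affine neighborhood of $x$. It is dominant because the generic fiber of $X\to S$ has dimension $d$. We apply Lemma~\ref{lem:qf} with $A=\Lambda[y_1,\dots,y_d]$, noting that $\omega_{Y/A}\cong\omega_Y$. It shows that $\Fitt_0(\Omega_{R/\Lambda}/\langle dy_1,\dots,dy_d\rangle)$ maps into $\mathfrak b$. Since $dy_j\equiv dx_j\bmod\fm^N\Omega_{R/\Lambda}$, this ideal agrees with $F$ modulo $\fm^N$. Thus $FR_\fm\subseteq\mathfrak b+\fm^NR_\fm$ for all $N$, and Krull's intersection theorem gives $FR_\fm\subseteq\mathfrak b$.
\end{proof}

\subsection{The cohomology annihilator}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
(i) We use Section~\ref{sec:product} with $A=R$ and $\psi=1$. Now $C$ need not be perfect, and $\sO_\cZ$ need not be bounded. Choose $n\geq1$ such that $c$ kills $\Ext^{>n}_R$ of finitely generated modules. We need two consequences of this.

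First, $c$ kills $\Tor_j^R(N,N')$ for all $j>n$ and all modules $N,N'$. We may take $N$ finitely generated, with syzygies $\Omega^jN$. The class of the extension $0\to\Omega^{n+1}N\to F_n\to\Omega^nN\to0$ lies in $\Ext^{n+1}_R(N,\Omega^{n+1}N)$. So multiplication by $c$ on $\Omega^nN$ factors through the free module $F_n$, and the assertion follows. In particular
\begin{equation}\label{eq:ctor}
c\,\sT_j=0\qquad\text{for }j>n .
\end{equation}

Second, represent $C$ by a bounded above complex $F^\bullet$ of finite free modules. Let $\rho\colon P\to C$ be the inclusion of the subcomplex of terms in degrees $\geq-n$. Then $P$ is perfect, and the cone of $\rho$ is $\Omega[n+1]$ for a finitely generated module $\Omega$. The map $C\to\Omega[n+1]$ factors through the quotient complex of terms in degrees $\leq0$, which is a resolution of $\coker(F^{-1}\to F^0)$. So this map comes from a class in $\Ext^{n+1}_R$, and it is killed by $c$. Hence there is a morphism
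\begin{equation}\label{eq:sigma}
\sigma\colon C\to P\qquad\text{with}\qquad\rho\sigma=c .
\end{equation}

Put $l=n+d$, and choose $Y'$, $\sK$ and $M$ as in Section~\ref{sec:product}. We write $C'$ and $P'$ for the pullbacks of $C$ and $P$ to $Y'$, and keep the names $\rho$ and $\sigma$. There is a cofiber sequence
\[
M_1\to C'\xrightarrow{\;u\;}M\to M_1[1],\qquad M_1=Rg_*\tau^{<-l}\sO_\cZ .
\]
The fibers of $Y\to X$, and hence those of $g$, have dimension at most $d-1$. So $Rg_*$ raises degrees by at most $d-1$, and $M_1\in D^{\leq-n-2}$. As $P'\in D^{\geq-n}$, we can write $\sigma=\sigma_1u$ for some $\sigma_1\colon M\to P'$. Put
\[
\varphi=u\rho\sigma_1\colon M\to M .
\]
We claim that
\begin{equation}\label{eq:phi}
c^{d-1}\varphi=c^d\cdot\mathrm{id}_M .
\end{equation}
By \eqref{eq:sigma} we have $(\varphi-c)u=0$, so $\varphi-c$ factors through a map $M_1[1]\to M$. Now $M\in D^{\geq-l}$, while $(Rg_*\tau^{\leq-l-d}\sO_\cZ)[1]\in D^{\leq-l-2}$. So that map in turn factors through $(Rg_*\mathscr N)[1]$, where
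\[
\mathscr N=\tau^{>-l-d}\,\tau^{<-l}\sO_\cZ .
\]
The complex $\mathscr N$ has at most $d-1$ nonzero cohomology sheaves, each killed by $c$ according to \eqref{eq:ctor}. Hence $c^{d-1}\mathrm{id}_{\mathscr N}=0$, which proves \eqref{eq:phi}.

Let $\alpha\colon C'\otimes M\to M$ be the action, and let $\nu$ be the multiplication of $C$. Since $u$ is a map of $C'$-modules, $\alpha\circ(1\otimes u)=u\circ\nu$. Define
\[
\lambda=\tr\bigl(\sigma\circ\nu\circ(1\otimes\rho)\bigr)\colon C\to R ,
\]
a trace taken on the perfect complex $P$ over $R$. By (T2) and (T1),
\[
\tr\bigl(\alpha\circ(1\otimes\varphi)\bigr)=\tr\bigl(\sigma_1\circ\alpha\circ(1\otimes u\rho)\bigr)=\tr\bigl(\sigma\circ\nu\circ(1\otimes\rho)\bigr)=1\otimes\lambda
\]
as maps $C'\to\sO_{Y'}$. Combining this with \eqref{eq:phi} gives $c^d\tr_M=1\otimes c^{d-1}\lambda$. By Proposition~\ref{prop:diag}, $\tr_M-\epsilon$ is negligible. So on a further $U$-blowup $c^d\epsilon=1\otimes c^{d-1}\lambda$. By adjunction, $c^d\pi^*$ is the composite of $c^{d-1}\lambda\colon C\to R$ with the unit map $R\to R\Gamma(Y',\sO_{Y'})$.

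(ii) If $R$ is quasi-excellent of finite dimension, then $\ca(R)$ cuts out its singular locus. Indeed, the category of finitely generated $R$-modules has a strong generator by \cite{DLT23}, and this implies the assertion by \cite[Thm.~1.1]{IT16}. So the $d$-th powers of the elements of $\ca(R)$ generate an ideal with radical $\mathfrak s$, and we conclude by (i).
\end{proof}

\section{Applications to pairs and to integral models}\label{sec:apps}

\subsection{Thrifty resolutions}

Let $X$ be a variety of dimension $d$ over a field $k$, and let $\Delta$ be a reduced divisor on $X$. Let $f\colon(Y,\Delta_Y)\to(X,\Delta)$ be a thrifty resolution \cite[\S2.5]{Kol13}. Thus $(Y,\Delta_Y)$ is a simple normal crossing pair, and each of its strata maps birationally onto its image. We count $Y$ as the stratum of codimension $0$. Let $J_j\subseteq\sO_X$ be the ideal of functions whose restriction to $f(W)$ lies in $J_{f(W)/k}$ for every stratum $W$ of codimension $j$.

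One of the conditions defining a rational pair is the vanishing of $R^if_*\omega_Y(\Delta_Y)$. We can bound its failure.

\begin{corollary}\label{cor:pairs}
The product $J_0J_1\cdots J_d$ annihilates $R^if_*\omega_Y(\Delta_Y)$ for all $i>0$.
\end{corollary}

\begin{proof}
Filter $\omega_Y(\Delta_Y)$ by the subsheaves generated by forms with poles along at most $j$ components. Taking residues identifies the $j$-th graded piece with $\bigoplus\omega_W$, where $W$ runs over the strata of codimension $j$. Apply Theorem~\ref{thm:jac} to each resolution $W\to f(W)$.
\end{proof}

The case $c=1$ of Theorem~\ref{thm:diff} recovers the invariance statement of \cite{God22}, with no conjecture and no appeal to \cite{Kov17}. We phrase thriftiness by means of a common open set, as is done in \cite[\S3]{God22}.

\begin{corollary}\label{cor:godfrey}
Let $(X,\Delta_X)$ and $(Y,\Delta_Y)$ be integral simple normal crossing pairs, with morphisms $f\colon X\to S$ and $g\colon Y\to S$. Suppose that there are modifications $X\leftarrow W_0\to Y$ over $S$ which are isomorphisms over a common open set $U$. Assume that $U$ contains the generic points of all strata of both pairs and that $\Delta_X|_U=\Delta_Y|_U$. Then
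\[
Rf_*\sO_X(-\Delta_X)\simeq Rg_*\sO_Y(-\Delta_Y).
\]
\end{corollary}

\begin{proof}
Write $\Delta_X=\sum D_i$ and $D_I=\bigcap_{i\in I}D_i$. Consider the modifications $\pi\colon W\to X$ that are isomorphisms over $U$. Blowups with center disjoint from $U$ are cofinal among them \cite[Thm.~2.11]{Con07}. Let $W_I$ be the disjoint union of the closures in $W$ of the components of $D_I\cap U$. Form the \v Cech complex
\[
\sK_W=\Bigl[\sO_W\to\bigoplus_{|I|=1}\sO_{W_I}\to\bigoplus_{|I|=2}\sO_{W_I}\to\cdots\Bigr],
\]
which is functorial in $W$. For $W=X$ it is the tensor product of the complexes $[\sO_X\to\sO_{D_i}]$, and it resolves $\sO_X(-\Delta_X)$ \cite[\S2]{God22}.

Let $T$ be a stratum of $X$. A blowup of $T$ with center disjoint from $U$ is the strict transform of $T$ in the blowup of $X$ with the same center. So the closures $T_W$ of $T\cap U$ in the various $W$ are cofinal among the modifications of $T$ that are isomorphisms over $T\cap U$. Since $T$ is regular, Theorem~\ref{thm:diff} applies on its affine open sets with $A=R$, $\psi=1$ and $V$ the trace of $U$. Together with the normality of $T$, it gives $\sO_T\simeq\varinjlim_WR\pi_*\sO_{T_W}$. Therefore
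\[
Rf_*\sO_X(-\Delta_X)\simeq\varinjlim_WR(f\pi)_*\sK_W .
\]
We may restrict the colimit to those $W$ that dominate $W_0$. It is then symmetric in $X$ and $Y$.
\end{proof}

If $f$ and $g$ are proper and $S$ has a dualizing complex, Grothendieck duality also gives $Rf_*\omega_X(\Delta_X)\simeq Rg_*\omega_Y(\Delta_Y)$. So if one thrifty resolution of a pair is rational, then all are.

\subsection{Integral models}

The Jacobian ideal commutes with base change. This yields bounds that do not deteriorate under wildly ramified extensions, and that do not require semistable reduction.

\begin{corollary}\label{cor:models}
Let $X$ be proper and flat over a discrete valuation ring $\Lambda$, with smooth, geometrically integral generic fiber of dimension $d$. Choose $\delta\in\Lambda\setminus\{0\}$ with $\delta\sO_X\subseteq J_{X/\Lambda}$. Then for every extension $\Lambda\subseteq\Lambda'$ of discrete valuation rings and every resolution $f\colon Y\to X_{\Lambda'}$, the kernel and cokernel of
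\[
H^i(X,\sO_X)\otimes_\Lambda\Lambda'\longrightarrow H^i(Y,\sO_Y)
\]
are annihilated by $\delta^{d+1}$, for all $i$.
\end{corollary}

\begin{proof}
The scheme $X_{\Lambda'}$ is a variety over $\Lambda'$ whose Jacobian ideal contains $\delta$. The cone of $\sO_{X_{\Lambda'}}\to Rf_*\sO_Y$ has cohomology sheaves only in degrees $0,\dots,d$. Each of them is killed by $\delta$, by Theorem~\ref{thm:jac}.
\end{proof}

The next statement is an analogue, for regular generic fibers, of Bartenwerfer's bound on the cohomology of power-bounded functions on smooth affinoids \cite{Bar79}.

\begin{corollary}
Let $R$ be a quasi-excellent domain of finite dimension, and let $\varpi\neq0$ be such that $R[1/\varpi]$ is regular. Then a single power of $\varpi$ annihilates $\varinjlim_YH^i(Y,\sO_Y)$ for all $i>0$, where $Y$ runs over the blowups of $\Spec R$ with center supported in $V(\varpi)$.
\end{corollary}

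\begin{proof}
As in the proof of Theorem~\ref{thm:uniform}(ii), some power of $\varpi$ lies in $\ca(R)$. Apply Theorem~\ref{thm:uniform}(i) with $V=\Spec R[1/\varpi]$.
\end{proof}

\appendix

\section{Examples and limits of the theorems}\label{sec:examples}

We work over an algebraically closed field $k$. The first example shows that the Jacobian ideal has the right order of magnitude, and that birationality cannot be dropped.

\begin{example}
Let $X=\Spec R$ be the cone over a smooth plane curve $E$ of degree $n\geq3$, and let $Y$ be the blowup of its vertex $\fm$. Then
\[
H^1(Y,\sO_Y)=\bigoplus_{j\geq0}H^1(E,\sO_E(j)).
\]
By Serre duality this is the $k$-dual of $R/\fm^{n-2}$, so its annihilator is $\fm^{n-2}$. The Jacobian ideal is generated in degree $n-1$.

Composing $Y\to X$ with a finite linear projection $X\to\mathbb A^2$ gives a proper, generically finite morphism of smooth surfaces. Its target has unit Jacobian ideal, but its first higher direct image of $\sO_Y$ is nonzero.
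\end{example}

The second example shows that the passage from $Y$ to $Y'$ in Theorems~\ref{thm:diff} and~\ref{thm:uniform} is necessary.

\begin{example}\label{ex:unbounded}
Let $X=\Spec k[x,y]$. Let $Y_1$ be obtained from the blowup $\widetilde X$ of the origin by gluing two distinct points of the exceptional curve. It is a modification of $X$. There is an exact sequence $0\to\sO_{Y_1}\to\sO_{\widetilde X}\to k\to0$, and every global function on $\widetilde X$ takes the same value at the two points. Hence $H^1(Y_1,\sO_{Y_1})=k$.

Let $Y_n\to X$ be the base change of $Y_1$ along the flat map $(x,y)\mapsto(x^n,y^n)$. It is again a modification, and
\[
H^1(Y_n,\sO_{Y_n})=k[x,y]/(x^n,y^n).
\]
No nonzero function annihilates all of these groups, although $\sH^1_X=0$.
\end{example}

\end{document}
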